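\documentclass{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\ex}{\mathbf{e}_x}
\newcommand{\bphi}{\boldsymbol{\phi}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Drag of Vanishing Wall Roughness]{Inertial Drag of Vanishing Wall Roughness: Steady Navier--Stokes Flow Through a Plane Channel}
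\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct exact, smooth, steady solutions of the three-dimensional Navier--Stokes equations in a channel whose friction coefficient stays bounded away from zero as the Reynolds number $Re$ tends to infinity. The only driving is a constant pressure gradient, and the walls are at rest and no-slip. The walls carry a roughness, depending on $Re$, of height $O(Re^{-1/2})$ and of arbitrarily small volume and surface area. The kinetic energy stays bounded, energy is dissipated at a rate of order one in every part of the channel, and the advective flux of momentum into the limiting flat walls is not zero. Vanishing roughness therefore supports both Taylor's momentum anomaly and the dissipation anomaly of long-time averages. The logarithmic decay of friction observed in experiments is not a property of all solutions in such channels. The case of exactly flat walls remains open.
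\end{abstract}
\maketitle

\section{Introduction}

Taylor \cite{Taylor} suggested in 1915 that a fluid may keep losing momentum to a wall at a finite rate while its viscosity tends to zero. Quan \& Eyink \cite{QE} gave this idea a precise form. For strongly convergent inviscid limits they identified the limiting wall stress with a nonlinear flux of momentum toward the wall, and they showed that the tangential part vanishes if the velocity is bounded and its normal component tends to zero uniformly at the wall. Their theorems leave open whether a flow with non-zero flux exists.

Experiments on pipes and channels point to an alternative \cite{Nikuradse,Jimenez,Eyink}. Over smooth walls the friction coefficient decays like $(\log Re)^{-2}$. Over walls with roughness of relative height $k$ it tends to a positive constant, of order $(\log k)^{-2}$ for small $k$. On this evidence a true anomaly needs roughness that survives in the limit. The rigorous theory for flat walls gives an upper bound independent of $Re$ \cite{CD}, and it is not known whether solutions attain it. Anomalous dissipation has been constructed for the Navier--Stokes equations with specially designed body forces \cite{BDL,Cheskidov}, and boundary-driven anomalies have been obtained for a hydrostatic model \cite{BBT}. For vanishing roughness, the theorem of G\'erard-Varet, Lacave, Nguyen \& Rousset \cite{GLNR} goes in the opposite direction: for planar flows with Navier slip, over finite times, suitable roughness does not affect the inviscid limit.

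We show here that roughness no taller than a Prandtl layer can sustain a friction coefficient of order one for all time. Let
\[
\Omega=\mathbb T\times(0,1)\times\mathbb T\ni\bx=(x,y,z),\qquad \mathbb T=\mathbb R/\mathbb Z,\qquad d=\min(y,1-y).
\]
In a smooth domain $\Omega'\subset\Omega$ we consider steady flow under a constant pressure gradient $G>0$,
\begin{equation}\label{NS}
\bu\cdot\nabla\bu+\nabla p-\nu\Delta\bu=G\ex,\qquad \dv\bu=0,\qquad \bu|_{\partial\Omega'}=0,
\end{equation}
with $p$ periodic. Velocities are extended by zero to $\Omega$. The bulk velocity, Reynolds number and friction coefficient are
\[
\bar U=\int_\Omega u_x,\qquad Re=\frac{\bar U}{\nu},\qquad C_f=\frac{G}{2\bar U^2}.
\]
The energy identity reads $\nu\int|\nabla\bu|^2=G\bar U=2C_f\bar U^3$, so $C_f$ also measures the normalized dissipation. Poiseuille flow has $C_f=6/Re$.

Our roughness consists of small grains of one shape. Fix a solid spheroid $K$ which is not a ball, centered at the origin and contained in the unit ball. Its Stokes resistance matrix is symmetric, positive definite and not a multiple of the identity \cite{HB}. Let $K_1$ be a rotation of $K$ such that $\ex$ is not an eigenvector of its resistance matrix $\cR_1$. Let $K_2,K_3$ be the rotations of $K_1$ by $\pm2\pi/3$ about $\ex$, with resistance matrices $\cR_2,\cR_3$. A \emph{rough channel of height $k$} is a connected $C^\infty$ domain obtained by removing from $\Omega$ finitely many translated and dilated copies of the $K_j$, each joined to a wall by a thin stalk, with everything removed lying in $\{d<k\}$.

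A cloud of such grains acts on the fluid through a Brinkman friction. We therefore begin with the system
\begin{equation}\label{NSB}
\begin{gathered}
\bu\cdot\nabla\bu+\nabla p-\nu\Delta\bu+M\bu=G\ex,\qquad \dv\bu=0,\qquad \bu|_{\partial\Omega}=0,\\
M=\nu\sum_{j=1}^3\alpha_j\cR_j,\qquad 0\le\alpha_j\in C_c^\infty(\{0<d<k\}).
\end{gathered}
\end{equation}
We say that a solution is \emph{adjustable} if there is a ball $O\Subset\Omega$ on whose closure all $\alpha_j$ are positive and the vectors $\cR_j\bu$ form a basis of $\mathbb R^3$.

\begin{theorem}\label{th1}
There are positive constants $G,C,\nu_0$, depending only on $K_1$, with the following property. For $0<\nu<\nu_0$ there are coefficients $\alpha_j$ with $k=C\sqrt\nu$ and a smooth adjustable solution of \eqref{NSB}, independent of $x$, such that
\[
\|\bu\|_{L^\infty}\le C,\qquad \bar U\ge C^{-1}.
\]
Moreover, for an integer $n\ge (C\sqrt\nu)^{-1}$,
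\begin{equation}\label{stripes}
\nu|\curl\bu|^2\ge C^{-1}\quad\text{where}\quad d\ge k\ \text{ and }\ \operatorname{dist}(nz,\mathbb Z)\ge\tfrac14 .
\end{equation}
\end{theorem}

\begin{remark}
Oblique grains deflect part of the streamwise flow and so drive a secondary circulation. This consists of cells of width $O(\sqrt\nu)$ which reach from one wall to the other, have speed of order one, and carry streamwise momentum back to the grains. The use of oblique roughness to drive secondary flow is familiar from experiments \cite{Stroock,NHM}. Cells of this aspect ratio appear in the work of Hassanzadeh, Chini \& Doering \cite{HCD} on optimal scalar transport at fixed energy, where the velocity is not required to solve a momentum equation. Our cells solve the Navier--Stokes equations exactly. Their vorticity is nearly constant, as in Batchelor's theory \cite{Batchelor}.
\end{remark}

The second step replaces the friction term by solid grains.

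\begin{theorem}\label{th2}
Fix $\nu,G>0$ and $0<k<\frac12$, and let $\bu$ be a smooth adjustable solution of \eqref{NSB}. Then there are rough channels $\Omega_i$ of height $k$, with the volume and surface area of the roughness tending to zero, and solutions $\bu_i\in C^\infty(\overline{\Omega_i})$ of \eqref{NS}, such that $\bu_i\to\bu$ in $L^4(\Omega)$ and in $C^\infty_{\rm loc}(\{d>k\})$.
\end{theorem}

\begin{remark}
That limits of flows in perforated domains solve a Brinkman system is a theorem of Allaire \cite{Allaire}, following Cioranescu \& Murat \cite{CM}. H\"ofer \cite{Hoefer} treats the evolution problem with vanishing viscosity. Our Lemma \ref{homog} is a variant of the classical argument. Theorem \ref{th2} is a converse statement: a \emph{given} large steady solution is attained, although neither uniqueness nor invertibility of the linearization is available. We remove the possible cokernel by adjusting the sizes of some grains. The use of unique continuation for this purpose is borrowed from transversality arguments such as \cite{ST}.
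\end{remark}

Together the two theorems give our main result.

\begin{theorem}\label{th3}
Let $G=1$. There are constants $C,\nu_0>0$ such that for every $0<\nu<\nu_0$ there exist a rough channel $\Omega_\nu$ of height $C\sqrt\nu$, whose roughness has volume and surface area at most $\nu$, and a solution $\bu^\nu\in C^\infty(\overline{\Omega_\nu})$ of \eqref{NS} with
\begin{equation}\label{main1}
C^{-1}\le \bar U\le\|\bu^\nu\|_{L^4(\Omega)}\le C,\qquad |\bu^\nu|\le C\ \text{ on }\{d\ge C\sqrt\nu\}.
\end{equation}
In particular $Re\to\infty$ as $\nu\to0$, while
\begin{equation}\label{main2}
\frac1{2C^2}\le C_f\le\frac{C^2}2,\qquad C^{-1}\le\nu\int_\Omega|\nabla\bu^\nu|^2\le C .
\end{equation}
For every open set $B\subset\Omega$,
\begin{equation}\label{main3}
\liminf_{\nu\to0}\ \nu\int_B|\nabla\bu^\nu|^2\ge C^{-1}|B|.
\end{equation}
\end{theorem}

As in \cite{QE}, the momentum flux toward the walls is measured with a window function. Let $\eta_\ell\in C_c^\infty(0,1)$ take values in $[0,1]$ and equal $1$ where $d\ge\ell$.

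\begin{corollary}\label{cor}
The solutions of Theorem \ref{th3} satisfy
\[
\lim_{\ell\to0}\lim_{\nu\to0}\Big(-\int_\Omega\nabla\eta_\ell\cdot(\bu^\nu\otimes\bu^\nu)\,\ex\Big)=1 .
\]
Thus all the momentum supplied by the pressure gradient reaches the limiting flat walls by advection.
\end{corollary}

\begin{remark}
Since the flows are steady, \eqref{main2} holds for long-time averages taken \emph{before} the limit $\nu\to0$, which is the order relevant to measurements. The empirical law would predict $C_f\sim(\log Re)^{-2}$ for $k\sim Re^{-1/2}$. We find instead the order of the flat-wall upper bound of \cite{CD}. Hence no proof that $C_f\to0$ for all solutions can be insensitive to changes of the wall within distance $O(Re^{-1/2})$. The effect is inertial. The Stokes flow in the same domain has $\bar U\ge(1-2k)^3/(12\nu)$, as one sees by inserting Poiseuille flow in $\{d>k\}$ into its variational principle. We know of no earlier construction of Navier--Stokes channel flows, driven only by a constant pressure gradient between walls converging to planes, with a non-vanishing friction coefficient.
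\end{remark}

\begin{remark}
Theorem \ref{th3} does not decide Taylor's question for a fixed smooth wall, nor the related inviscid limit problem \cite{Kato,EQ}. Our roughness depends on $\nu$, is specially arranged, and is not a graph. We make no claim of stability, and the lower bound on $C_f$ given by the proof is very small. Finally, the secondary flow tends to zero only weakly. The flux in Corollary \ref{cor} is therefore carried by a limiting Reynolds stress, and the strong convergence assumed in \cite{QE} does not hold.
\end{remark}

\section{Preliminaries}

\subsection{Flows independent of $x$}
Let $n$ be an even integer and put
\[
Y=ny,\qquad Z=nz,\qquad D=nd=\min(Y,n-Y),\qquad \varepsilon=\nu n .
\]
Functions of $(Y,Z)$ will be $2$-periodic in $Z$, and derivatives of such functions are taken in $(Y,Z)$. For a stream function $\Psi$ let $\bv=(\Psi_Z,-\Psi_Y)$ and $\omega=-\Delta\Psi$. Then $\bv\cdot\nabla\bv=\omega\nabla\Psi+\frac12\nabla|\bv|^2$. Suppose that
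\begin{equation}\label{reduced}
\bv\cdot\nabla U-\varepsilon\Delta U+mU=G/n,\qquad
\omega\nabla\Psi+\nabla\Phi-\varepsilon\Delta\bv=\bff .
\end{equation}
Then $\bu=(U,\bv)$ and $p=\Phi-\frac12|\bv|^2$ satisfy the differential equations in \eqref{NSB}, provided that
\begin{equation}\label{Mu}
M\bu=n\,(mU,-\bff).
\end{equation}

\subsection{Stokes flow past a grain}\label{sec:stokes}
We use the following standard facts \cite[Chapter V]{Galdi}. Let $\bphi$ be a fixed smooth solenoidal field with bounded derivatives, and let $0<\varrho\le1$. Outside $\bx_0+\varrho K_j$ there is a unique decaying solution of $-\Delta\bW+\nabla P=0$, $\dv\bW=0$ which equals $-\bphi$ on the grain. We extend it by $-\bphi$ inside. By scaling, $\int|\nabla\bW|^2\le C\varrho$, and outside the grain
\begin{equation}\label{decay}
|\nabla^l\bW|\le C_l\,\varrho\,|\bx-\bx_0|^{-1-l},\qquad |\nabla^lP|\le C_l\,\varrho\,|\bx-\bx_0|^{-2-l}.
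\end{equation}
The rescaled boundary data are $-\bphi(\bx_0)+O(\varrho)$ in every $C^l$ norm. By the definition of the resistance matrix, on any sphere enclosing the grain, with outer normal $\mathbf n$,
\begin{equation}\label{force}
\int(\partial_{\mathbf n}\bW-P\mathbf n)\,dS=\varrho\,\cR_j\bphi(\bx_0)+O(\varrho^2).
\end{equation}

\begin{lemma}\label{cone}
There is $\theta>0$ such that, if $\mathbf a,\mathbf b\in\mathbb R^2$ have length at most $\theta$, the vectors $\cR_j(1,\mathbf a)$ form a basis in which $(1,\mathbf b)$ has positive coordinates.
\end{lemma}

\begin{proof}
The vectors $\cR_j\ex$ have the same positive $x$-component, and their transverse parts are the vertices of an equilateral triangle centered at $0$. This proves the claim for $\mathbf a=\mathbf b=0$. The claim is an open condition.
\end{proof}

\section{Proof of Theorem 1}

In Sections \ref{s1}--\ref{s3}, $C$ and $c$ denote positive absolute constants.

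\subsection{An exact array of slender cells}\label{s1}
On the cell $R=(0,n)\times(0,1)$ let
\[
\Psi_0=Z(1-Z)-\mu E(Y)\sin\pi Z,\qquad E=e^{-\pi Y}+e^{-\pi(n-Y)},\qquad\mu=\tfrac1{100}.
\]
Then $-\Delta\Psi_0=2$. The harmonic term makes the fluid cross the line $Z=\frac12$ near the ends of the cell. Write $\zeta=\min(Z,1-Z)$. If $\Psi$ vanishes at $Z=0,1$ and $|\nabla(\Psi-\Psi_0)|\le\frac1{100}$, then $|\Psi_Z-(1-2Z)|\le\frac1{10}$. Hence
\begin{equation}\label{shape}
\tfrac25\zeta\le\Psi\le\tfrac{11}{10}\zeta,\qquad
\Psi_Z\ge\tfrac25\ \text{ for }Z\le\tfrac14,\qquad \Psi_Z\le-\tfrac25\ \text{ for }Z\ge\tfrac34 .
\end{equation}
In particular $\Psi\ge\frac1{10}$ where $\zeta\ge\frac14$.

\begin{lemma}\label{cells}
For $0<\eta\le\frac1{100}$ there is $\kappa_0\in(0,1]$ with the following property. If $n\ge10$ and $\varepsilon n\le\kappa_0$, there are smooth functions $\Psi,\Phi$ on $(0,n)\times\mathbb R/2\mathbb Z$, with $\Psi$ odd in $Z$, which solve
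\[
\omega\nabla\Psi+\nabla\Phi-\varepsilon\Delta\bv=0
\]
and satisfy in $R$
\begin{equation}\label{cell1}
|\nabla(\Psi-\Psi_0)|\le\eta,\qquad 0\le\omega\le2,\qquad \omega\ge1\ \text{ where }\Psi\ge\tfrac1{20}.
\end{equation}
Where $D\ge1$ they also satisfy
\begin{equation}\label{cell2}
\varepsilon|\nabla\omega|+\varepsilon^{1/2}|\nabla^2\Psi|+|\nabla\Phi|\le C .
\end{equation}
\end{lemma}

\begin{proof}
For $0<\delta\le\frac1{30}$ let $\Sigma$ be the closed convex set of $\sigma\in C(\bar R)$ such that $0\le\sigma\le2$ everywhere and $\sigma\le\delta$ on $\{\zeta\ge\delta\}$. Extend $\sigma\in\Sigma$ by zero to the strip $\mathbb R\times(0,1)$, and let $\varphi$ be the bounded solution of $-\Delta\varphi=\sigma$ with zero boundary values. The gradient of the Green function of the strip at separation $r$ is at most $Cr^{-1}e^{-cr}$. Therefore $\|\nabla\varphi\|_\infty\le C\delta\log(1/\delta)$, uniformly in $n$. Fix $\delta$ so that this is at most $\eta$, and put $\Psi=\Psi_0-\varphi$. Then \eqref{shape} holds and $|\Delta\Psi|\le2$.

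With $\bv$ the velocity of $\Psi$, solve the linear problem
\[
\bv\cdot\nabla w-\varepsilon\Delta w=0\ \text{ in }R,\qquad w|_{Z=0,1}=0,\qquad w|_{Y=0,n}=w_0(Z).
\]
Here $w_0\in C_c^\infty(0,1)$ is fixed, $0\le w_0\le2$, and $w_0=2$ for $\zeta\ge\delta/20$. After odd reflection this is a Dirichlet problem on a cylinder with H\"older continuous drift. So $\sigma\mapsto\hat\sigma=2-w$ is continuous and compact on $\Sigma$, and $0\le\hat\sigma\le2$.

We check that $\hat\sigma\in\Sigma$. Put $t=\delta/5$. On the band $\{t/2<\Psi<3t/2,\ Z<\frac14\}$ consider
\[
\beta=8t^{-2}(\Psi-t)^2+C_1\varepsilon t^{-2}Y .
\]
We have $\bv\cdot\nabla\Psi=0$, $|\Delta(\Psi-t)^2|\le C$ and $\bv\cdot\nabla Y\ge\frac25$. Hence $\beta$ is a weak supersolution for a large absolute constant $C_1$. On the two long sides of the band $\beta\ge2\ge\hat\sigma$. On its ends $\zeta\ge\delta/11$, so that $\hat\sigma=0$. The maximum principle gives $\hat\sigma\le\beta$, and thus $\hat\sigma\le C_1\kappa_0t^{-2}$ on the curve $\{\Psi=t,\ Z<\frac14\}$. Replacing $Y$ by $n-Y$ gives the same bound on $\{\Psi=t,\ Z>\frac34\}$. By the maximum principle again, the bound holds throughout $\{\Psi\ge t\}$, which contains $\{\zeta\ge\delta\}$. It suffices to take $\kappa_0\le\delta t^2/C_1$.

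Schauder's theorem gives a fixed point, for which $\omega=2-\sigma=w$. Its odd periodic extension solves $\bv\cdot\nabla\omega=\varepsilon\Delta\omega$ and is smooth by elliptic regularity. So $\omega\nabla\Psi-\varepsilon\Delta\bv$ is curl-free. Its $Z$-component is odd, and it therefore has a periodic potential $-\Phi$. Since $\Psi\ge\frac1{20}$ implies $\zeta\ge\delta$, \eqref{cell1} follows.

The interior gradient estimate on discs of radius $\varepsilon$ gives $|\nabla\omega|\le C/\varepsilon$ for $D\ge\frac12$. This bounds $\nabla\Phi$. With $|\omega|\le2$ it also gives $\|\omega\|_{C^{1/2}}\le C\varepsilon^{-1/2}$ there, and the interior Schauder estimate completes \eqref{cell2}.
\end{proof}

We now fix the absolute constants
\[
b=\mu e^{-3\pi},\qquad D_1=4/\sqrt b,\qquad c_0=\tfrac12\mu e^{-\pi D_1},\qquad \eta=\frac{c_0}{1+\pi D_1}\le\frac b8 .
\]
An absolute constant $\kappa\le\kappa_0(\eta)$ will be chosen in Lemma \ref{axial}. For all small $\nu$ there is an even $n\ge8D_1$ with
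\begin{equation}\label{nchoice}
\kappa/2\le\nu n^2=\varepsilon n\le\kappa .
\end{equation}
Let $\Psi,\Phi$ be given by Lemma \ref{cells}. Note that $\varepsilon\le1/n$ and $|\Psi-\Psi_0|\le\eta$ in $R$.

\subsection{Closing the cells at the walls}\label{s2}
Let $a=a(D)$ be smooth and non-decreasing, equal to $0$ for $D\le1$ and to $1$ for $D\ge2$. Put
\[
A=a^3,\qquad \tilde\Psi=A\Psi,\qquad \tilde\Phi=\Phi_*+A^2(\Phi-\Phi_*).
\]
In each half of the channel, $\Phi_*$ denotes the value of $\Phi$ at some point of that half with $D=1$. Let $\tilde\bv,\tilde\omega$ be the velocity and vorticity of $\tilde\Psi$, and define
\[
\bff=\tilde\omega\nabla\tilde\Psi+\nabla\tilde\Phi-\varepsilon\Delta\tilde\bv,\qquad \cL=\tilde\bv\cdot\nabla-\varepsilon\Delta .
\]
The field $\bff$ is smooth and vanishes unless $1\le D\le2$. In that region, \eqref{cell1} and \eqref{cell2} give
\[
|\tilde\omega|\le Ca,\quad |\nabla\tilde\Psi|\le Ca^2,\quad |\nabla\tilde\Phi|\le CA,\quad
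\varepsilon|\nabla\tilde\omega|\le C(A+a^2\sqrt\varepsilon+\varepsilon).
\]
Since $|\Delta\tilde\bv|=|\nabla\tilde\omega|$ and $a^2\sqrt\varepsilon\le A+\varepsilon$, we obtain
\begin{equation}\label{fbound}
|\bff|\le C\,(A+1/n)\,\mathbf 1_{\{1\le D\le2\}} .
\end{equation}

The next lemma expresses that a fluid particle receives only a bounded total impulse during one visit to a wall.

\begin{lemma}\label{clock}
There is a smooth function $\vartheta$ with
\[
|\vartheta|\le C\min(D,1),\qquad \cL\vartheta\ge c_0A\,\mathbf 1_{\{D\le3\}}-C/n .
\]
\end{lemma}

\begin{proof}
Fix three smooth functions. The first, $\lambda$, is even, takes values in $[0,1]$, equals $1$ on $[0,\frac14-\frac{3b}4]$ and vanishes on $[\frac14-\frac b2,\infty)$. The second, $T$, is odd and non-decreasing, is the identity on $[0,3]$ and is constant on $[4,\infty)$. The third, $\rho$, equals $1$ on $[0,\frac14]$ and $-1$ on $[\frac34,1]$. Set
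\[
\vartheta=\rho(Y/n)\,\lambda(\tilde\Psi)\,T(D\cos\pi Z).
\]
This function is even in $Z$, so it is enough to work in $R$. Write $s=Z-\frac12$.

If $D\le3$, then $\mu E\ge b$, so that
\[
0\le\tilde\Psi\le\tfrac14-s^2-b\cos\pi s+\eta\le\tfrac14-\tfrac{3b}4 .
\]
Hence $\lambda=T'=1$ there. If $D\ge4$, then $\mu E\le b/8$, so that $\Psi\ge\frac14-s^2-\frac b4$. On the support of $\lambda(\Psi)$ this forces $|\cos\pi Z|\ge2|s|\ge\sqrt b$. On that support the factor $T$ is therefore locally constant for $D>D_1$. In particular $\vartheta$ is smooth. Also $|\Delta\vartheta|\le C$, because $\nabla\tilde\Psi$ and $\Delta\tilde\Psi$ are bounded. Since $\tilde\bv\cdot\nabla\tilde\Psi=0$,
\[
\cL\vartheta=\lambda T'\,\rho\;\tilde\bv\cdot\nabla(D\cos\pi Z)+O(1/n),
\]
and the first term vanishes unless $1\le D\le D_1$.

For $1\le Y\le D_1$ we have $\rho=1$ and
\[
\tilde\bv\cdot\nabla(Y\cos\pi Z)=A\,[\Psi_Z\cos\pi Z+\pi Y\Psi_Y\sin\pi Z]+\pi YA'\Psi\sin\pi Z .
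\]
The last term is non-negative. With $\Psi_0$ in place of $\Psi$, the bracket is at least
\[
\tfrac12\cos^2\pi Z+\mu e^{-\pi D_1}\sin^2\pi Z\ge2c_0 .
\]
Here we used $(1-2Z)\cos\pi Z\ge\frac2\pi\cos^2\pi Z$ and $-E'\ge e^{-\pi Y}$. Passing to $\Psi$ changes the bracket by at most $\eta(1+\pi D_1)=c_0$. Near the other wall the same computation applies after the reflection $Y\mapsto n-Y$, which produces a sign that is cancelled by $\rho=-1$.
\end{proof}

\subsection{The streamwise velocity}\label{s3}
Fix a smooth concave function $q$ on $[0,\infty)$ with $q(0)=0$, $q=1$ on $[1,\infty)$ and $q''\le-1$ on $[0,\frac12]$. Then $q(D)\ge\min(D,1)$ and $\tilde\bv\cdot\nabla q(D)=0$. Fix also $\chi\in C_c^\infty(\frac14,3)$ with values in $[0,1]$ and equal to $1$ on $[\frac12,2]$. For $0<\gamma\le1$ put
\[
m=\chi(D)\,(\gamma A+1/n),
\]
and let $U$ be the smooth periodic solution of
\[
(\cL+m)U=G/n,\qquad U|_{Y=0,n}=0 .
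\]

\begin{lemma}\label{axial}
For suitable absolute constants $\gamma$ and $\kappa$,
\[
cG\min(D,1)\le U\le CG .
\]
\end{lemma}

\begin{proof}
For the lower bound let $\underline U=C_2\,q(D)-\vartheta$, with $C_2\ge1$ so large that $q(D)\le\underline U\le2C_2$. This function vanishes on the walls. With $\gamma=c_0/(2C_2)$, Lemma \ref{clock} gives
\[
(\cL+m)\underline U\le(2C_2\gamma-c_0)A\,\mathbf 1_{\{D\le3\}}+C/n=C/n .
\]
By comparison, $U\ge G\underline U/C$.

For the upper bound fix smooth even functions $J$ and $\lambda_1$. We take $J(s)=|s|$ for $|s|\ge\frac1{20}$, and we take $\lambda_1\in C_c^\infty(-\frac1{10},\frac1{10})$ non-negative and equal to $1$ for $|s|\le\frac1{20}$. By \eqref{shape}, the function $H=\lambda_1(\Psi)\operatorname{sgn}(\cos\pi Z)$ is smooth and satisfies
\[
\bv\cdot\nabla H=0,\qquad \Psi_ZH\ge\tfrac25\lambda_1(\Psi),\qquad |\Delta(YH/n)|\le C_3 .
\]
Put $W_0=(C_3+1)J(\Psi)+YH/n$. For $D\ge2$,
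\[
\cL W_0\ge(C_3+1)\,\varepsilon\,\big(J'(\Psi)\,\omega-J''(\Psi)|\nabla\Psi|^2\big)+\frac{2\lambda_1(\Psi)}{5n}-C_3\varepsilon .
\]
Where $|\Psi|\ge\frac1{20}$ the right side is at least $\varepsilon$, by \eqref{cell1}. Elsewhere it is at least $\frac2{5n}-C\varepsilon$. The constants $C_3$ and $C$ involve only the bounds on $\nabla\Psi$ and $\omega$, and so do not depend on $\kappa$. We now choose $\kappa$ so small that $\cL W_0\ge\varepsilon$ throughout $\{D\ge2\}$.

Let $W=C_4+q(D)+AW_0$. For $D\ge2$ we have $\cL W=\cL W_0\ge\varepsilon$. For $D\le\frac12$ we have $\cL W=-\varepsilon q''\ge\varepsilon$. For $\frac12\le D\le2$, both $\tilde\bv$ and $\nabla(AW_0)$ are $O(a^2)$ and $\Delta W$ is bounded, so
\[
\cL W\ge-C(A+1/n)\ge-Cm/\gamma,\qquad m\ge1/n\ge\varepsilon .
\]
For a large absolute constant $C_4$ it follows that $W\ge0$ and $(\cL+m)W\ge\varepsilon$ everywhere. By comparison and \eqref{nchoice}, $U\le GW/(\varepsilon n)\le CG$.
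\end{proof}

\subsection{Choice of the grain densities}
The fields $U,\tilde\Psi,\tilde\Phi$ solve \eqref{reduced}, and $\bu=(U,\tilde\bv)$ vanishes on the walls. Neither $\tilde\bv$ nor $\bff$ depends on $G$, and both vanish for $D\le1$. By \eqref{fbound} and Lemma \ref{axial},
\[
|\tilde\bv|\le\frac CG\,U,\qquad |\bff|\le\frac CG\,mU .
\]
Fix $G$ so large that $C/G\le\theta$. Since $U>0$ in $\Omega$, Lemma \ref{cone} shows that the vectors $\cR_j\bu$ form a basis at every point. Equation \eqref{Mu} then determines smooth coefficients $\alpha_j$. They are positive where $m>0$ and vanish where $m=0$. So $\bu$ is an adjustable solution of \eqref{NSB}, with the $\alpha_j$ compactly supported in $\{0<d<3/n\}$. By \eqref{nchoice}, $n$ is comparable to $\nu^{-1/2}$.

The bounds on $\|\bu\|_\infty$ and $\bar U$ follow from Lemma \ref{axial}. Finally, for $D\ge2$ the streamwise vorticity of $\bu$ is $n\omega$. By \eqref{shape} and \eqref{cell1}, $|\omega|\ge1$ where $\operatorname{dist}(Z,\mathbb Z)\ge\frac14$. This gives \eqref{stripes}. \qed

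\section{Proof of Theorem 2}

In this section $\nu$ and $\bu$ are fixed, and constants may depend on them. Let $V$ be the space of solenoidal fields in $H_0^1(\Omega)$. Recall that $V$ embeds compactly in $L^4(\Omega)$.

\subsection{Adjusting the densities}
For $\bxi\in C_c^\infty(O;\mathbb R^3)$ define $\alpha_j^{\bxi}$, equal to $\alpha_j$ outside $O$, by
\[
M_{\bxi}=\nu\sum_j\alpha_j^{\bxi}\cR_j,\qquad M_{\bxi}\bu=M\bu+\bxi .
\]
For $\bxi$ small we have $\frac12\alpha_j\le\alpha_j^{\bxi}\le2\alpha_j$. Let $S_{\bxi}:H^{-1}(\Omega)\to V$ be the solution operator of $-\nu\Delta\bw+M_{\bxi}\bw+\nabla\pi=\bg$. For $\bw\in L^4(\Omega;\mathbb R^3)$ put
\[
\cN(\bw)=G\ex-\dv\big((\bu+\bw)\otimes(\bu+\bw)\big),\qquad
\cF(\bw,\bxi)=\bu+\bw-S_{\bxi}\cN(\bw).
\]
Then $\cF(0,0)=0$. For $\bxi$ in any finite-dimensional space, $\cF$ is a smooth map into $L^4$ near the origin, with derivative
\[
\cF'(\bw,\bxi)=\bw+S_0\dv(\bu\otimes\bw+\bw\otimes\bu)+S_0\bxi
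\]
at the origin.

\begin{lemma}\label{onto}
There is a finite-dimensional space $\Xi\subset C_c^\infty(O;\mathbb R^3)$ such that $\cF':L^4\times\Xi\to L^4$ has a bounded right inverse $\cQ$.
\end{lemma}

\begin{proof}
The operator $\cF'(\cdot,0)$ is a compact perturbation of the identity. It is therefore enough to show that any $\bg\in L^{4/3}$ which annihilates all $\cF'(\bw,\bxi)$ is zero. Put $\bphi=S_0\bg$ and use the symmetry of $S_0$. Varying $\bxi$ gives $\bphi=0$ in $O$. Varying $\bw$ gives $\bg=\bu\cdot\nabla\bphi+\sum_iu_i\nabla\phi_i$. Thus
\[
-\nu\Delta\bphi+M\bphi+\nabla\pi=\bu\cdot\nabla\bphi+\sum_iu_i\nabla\phi_i,\qquad\dv\bphi=0,
\]
and $\bphi$ is smooth in $\Omega$. Take the curl, and use also $\Delta\bphi=-\curl\curl\bphi$. The pair $\Theta=(\bphi,\curl\bphi)$ then satisfies $|\Delta\Theta|\le C(|\Theta|+|\nabla\Theta|)$. By Aronszajn's theorem \cite{Aronszajn}, a vector-valued solution of this inequality in a connected domain which vanishes on an open set is identically zero. So $\bphi=0$, and hence $\bg=0$.
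\end{proof}

Fix a small closed ball $\Xi_0$ about $0$ in $\Xi$.

\subsection{The rough channels}
Divide $\Omega$ into cubes $Q$ of side $h$, where $1/h$ is a large integer, with centers $\bx_Q$. Put $\bx_{Q,j}=\bx_Q+\frac13(j-2)h\ex$ for $j=1,2,3$. The balls of radius $h/8$ about these points are disjoint and lie in $Q$. Whenever $\alpha_j(\bx_Q)>0$, place the grain
\[
\bx_{Q,j}+h^3\alpha_j^{\bxi}(\bx_Q)K_j,\qquad\bxi\in\Xi_0 .
\]
It lies inside the closed ball $B_{Q,j}$ of radius $3h^3\alpha_j(\bx_Q)$ about $\bx_{Q,j}$. Choose diffeomorphisms $\Gamma_{\bxi}$ of $\bar\Omega$, depending smoothly on $\bxi$, which are radial in each $B_{Q,j}$, equal the identity elsewhere, and map the grains with parameter $0$ onto those with parameter $\bxi$.

Seen from the center of one grain, the other balls $B_{Q,j}$ subtend a total solid angle $O(h^{-3}h^4)=O(h)$. We can therefore choose successively disjoint straight segments, one from each center to the nearer wall, which avoid the other balls. Their union $\Lambda$ is preserved by $\Gamma_{\bxi}$.

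Let $\Omega^{h,0}_{\bxi}$ be the complement of the grains. For small $\delta>0$, remove from $\Omega_0^{h,0}$ the cylinders of radius $\delta$ about the segments. Round off the junctions by adding solid within distance $C_h\delta$ of $\Lambda$. Let $\Omega^{h,\delta}_{\bxi}$ be the image of the resulting domain under $\Gamma_{\bxi}$. It is a rough channel of height $k$, and its roughness has volume and surface area at most $Ch^3+C_h\delta$.

Let $V^{h,\delta}_{\bxi}\subset V$ consist of the fields vanishing outside $\Omega^{h,\delta}_{\bxi}$. Let $S^{h,\delta}_{\bxi}:H^{-1}(\Omega)\to V^{h,\delta}_{\bxi}$ be the Stokes solution operator with viscosity $\nu$. These operators are bounded uniformly in $h,\delta,\bxi$.

For fixed $h,\delta$, the map $(\bxi,\bg)\mapsto S^{h,\delta}_{\bxi}\bg$ is continuous into $L^4$. Indeed, if $\bxi'\to\bxi$, the Piola transforms associated with $\Gamma_{\bxi'}\circ\Gamma_{\bxi}^{-1}$ carry a test field in $V^{h,\delta}_{\bxi}$ to test fields in $V^{h,\delta}_{\bxi'}$ which converge to it in $H^1$. Hence every weak limit of the solutions solves the limiting problem.

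\begin{lemma}\label{homog}
For every compact set $\mathcal C\subset H^{-1}(\Omega)$,
\[
\lim_{h\to0}\ \limsup_{\delta\to0}\ \sup_{\bxi\in\Xi_0,\ \bg\in\mathcal C}\|S^{h,\delta}_{\bxi}\bg-S_{\bxi}\bg\|_{L^4}=0 .
\]
\end{lemma}

\begin{proof}
By compactness, it suffices in each of the two limits to consider convergent sequences of parameters and data, with limits $\bxi$ and $\bg$, and to identify the weak $H^1$ limit $\bw$ of the solutions.

\emph{The limit $\delta\to0$.} Clearly $\bw\in V^{h,0}_{\bxi}$, and $\bw$ satisfies the Stokes equation against smooth solenoidal fields compactly supported in $\Omega^{h,0}_{\bxi}\setminus\Lambda$. We show that such fields are dense in $V^{h,0}_{\bxi}$. Let $\bphi\in C_c^\infty(\Omega^{h,0}_{\bxi})$ be solenoidal. Near one segment use an axial coordinate $s$ and a transverse position $\br$, and split $\bphi=\bphi_\parallel+\bphi_\perp$ accordingly. The homotopy formula for the retraction onto the axis gives $\bphi=\curl\mathbf A$, where
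\[
\mathbf A(s,\br)=\int_0^1(\bphi_\perp+t\bphi_\parallel)(s,t\br)\times\br\,dt .
\]
This potential is smooth, is $O(|\br|)$, and vanishes near both ends of the segment. Let $\chi_\tau$ be a smooth function of $\log|\br|/\log\tau$, equal to $1$ for $|\br|\le\tau^2$ and to $0$ for $|\br|\ge\tau$. Then
\[
|\nabla\chi_\tau|+|\br||\nabla^2\chi_\tau|\le\frac{C}{|\br||\log\tau|},\qquad
\|\curl(\chi_\tau\mathbf A)\|_{H^1}^2\le\frac C{|\log\tau|} .
\]
The field $\bphi-\curl(\chi_\tau\mathbf A)$ vanishes near the segment. Doing this for every segment and letting $\tau\to0$ proves density. So $\bw=S^{h,0}_{\bxi}\bg$.

\emph{The limit $h\to0$.} Let $\bphi\in C_c^\infty(\Omega)$ be solenoidal. For a grain with center $\bx_0$ and size $\varrho\le Ch^3$, take $(\bW,P)$ from Section \ref{sec:stokes}. In the shell $h/16<|\bx-\bx_0|<h/8$ the field $\bW$ is solenoidal and has zero flux through spheres. By \eqref{decay} and scaling, it has there a vector potential whose derivatives of order $l\le3$ are $O(\varrho h^{-l})$. Cutting off this potential and the pressure inside the shell gives a pair $(\tilde\bW,\tilde P)$ supported in $|\bx-\bx_0|<h/8$, with $\dv\tilde\bW=0$. Outside the grain, $-\Delta\tilde\bW+\nabla\tilde P$ is supported in the shell and is bounded by $C\varrho h^{-3}\le C$. By the divergence theorem its integral is given by \eqref{force}.

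Let $\bW_h$ be the sum of the fields $\tilde\bW$ over all grains, and let $\bff_h$ be the sum of these shell terms. Then
\[
\|\nabla\bW_h\|_{L^2}\le C,\qquad\|\bW_h\|_{L^2}\le Ch^2,\qquad\|\bff_h\|_{L^\infty}\le C .
\]
By \eqref{force}, the average of $\bff_h$ over $Q$ differs from $\sum_j\alpha_j^{\bxi}\cR_j\bphi$ at $\bx_Q$ by $o(1)$, uniformly in $Q$. Hence $\bW_h\rightharpoonup0$ in $H^1$ and $\nu\bff_h\rightharpoonup M_{\bxi}\bphi$ in $L^2$. The field $\bphi+\bW_h$ vanishes on the grains and is an admissible test field. The solutions $\bw_h$, with data $\bg_h$, are solenoidal and vanish on the grains. Integration by parts therefore gives
\[
\langle\bg_h,\bphi+\bW_h\rangle=\nu\int\nabla\bw_h:\nabla\bphi+\nu\int\bff_h\cdot\bw_h .
\]
Since $\bg_h\to\bg$ in $H^{-1}$ and $\bw_h\to\bw$ in $L^2$, we can pass to the limit and obtain $\bw=S_{\bxi}\bg$.
\end{proof}

\subsection{The nonlinear problem}
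Define $\cF^{h,\delta}$ as $\cF$, with $S^{h,\delta}_{\bxi}$ in place of $S_{\bxi}$. For $\bs$ small in $L^4$ write $\cQ\bs=(\bw,\bxi)$, so that $\bxi\in\Xi_0$, and put
\[
\mathcal T(\bs)=\bs-\cF^{h,\delta}(\cQ\bs).
\]
Since $\bs=\cF'(\bw,\bxi)$, the term $\bw$ cancels:
\[
\mathcal T(\bs)=S_0\dv(\bu\otimes\bw+\bw\otimes\bu)+S_0\bxi-\bu+S^{h,\delta}_{\bxi}\cN(\bw).
\]
Thus $\mathcal T(\bs)\in V$ and $\|\mathcal T(\bs)\|_{H^1}\le C_5$, with $C_5$ independent of $h$, $\delta$ and the small field $\bs$. For $r>0$ the set
\[
\mathcal K_r=\{\bs\in V:\ \|\bs\|_{L^4}\le r,\ \|\bs\|_{H^1}\le C_5\}
\]
is convex and compact in $L^4$. If $r$ is small, then on $\mathcal K_r$
\[
\|\bs-\cF(\cQ\bs)\|_{L^4}\le Cr^2\le r/2 .
\]
As $\bs$ ranges over $\mathcal K_r$, the data $\cN(\bw)$ form a compact subset of $H^{-1}$. By Lemma \ref{homog}, taking first $h$ and then $\delta$ small gives
\[
\|(\cF-\cF^{h,\delta})(\cQ\bs)\|_{L^4}\le r/2\qquad\text{on }\mathcal K_r .
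\]
So $\mathcal T$ maps $\mathcal K_r$ continuously into itself, and it has a fixed point by Schauder's theorem.

At the fixed point $\bu+\bw=S^{h,\delta}_{\bxi}\cN(\bw)$. This says that $\bu+\bw$ is a weak $H^1$ solution of \eqref{NS} in $\Omega^{h,\delta}_{\bxi}$, and $\|\bw\|_{L^4}\le Cr$. Such solutions are smooth up to a smooth boundary \cite[Chapter IX]{Galdi}. Now let $r\to0$, choosing $h$ and then $\delta$ so that also $Ch^3+C_h\delta\to0$. The solutions converge to $\bu$ in $L^4$ and are bounded in $H^1$. Interior regularity then gives convergence in $C^\infty_{\rm loc}(\{d>k\})$. \qed

\section{Proof of Theorem 3}

For each small $\nu$, apply Theorem \ref{th2} to the solution $\bu$ of Theorem \ref{th1}. Choose a member of the approximating sequence so close to $\bu$, in $L^4(\Omega)$ and in $C^1(\{d\ge2k\})$, that the following hold with larger constants: the lower bound on $\bar U$, an upper bound on the $L^4$ norm, and, on $\{d\ge2k\}$, the pointwise bound and \eqref{stripes}. The volume and area of the roughness can be made as small as we wish at the same time. The substitution
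\[
(\bu,p,\nu)\mapsto(G^{-1/2}\bu,\ G^{-1}p,\ G^{-1/2}\nu)
\]
normalizes the fixed constant $G$ to $1$. This proves \eqref{main1}, and \eqref{main2} follows from the energy identity.

The indicator function of the set in \eqref{stripes}, with $2k$ in place of $k$, converges weakly to $\frac12$ as $\nu\to0$. Since $|\curl\bu|^2\le2|\nabla\bu|^2$, this gives \eqref{main3}. \qed

\subsection*{Proof of Corollary \ref{cor}}
For fixed $\ell$ and small $\nu$, the solenoidal field $\eta_\ell(y)\ex$ is supported in $\Omega_\nu$. Testing \eqref{NS} with it gives
\[
-\int_\Omega\eta_\ell'\,u^\nu_yu^\nu_x=\int_\Omega\eta_\ell+\nu\int_\Omega\eta_\ell''\,u_x^\nu .
\]
By \eqref{main1} the last term tends to zero with $\nu$, and $\int\eta_\ell\to1$ as $\ell\to0$. \qed

\end{document}
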